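\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Sone}{\mathbb{S}^1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The ovals conjecture]
{Green's function inequalities, conformal maps
and the ovals conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{quote}
{\footnotesize{\bfseries Abstract.}
We prove the ovals conjecture of Benguria and Loss: on a closed curve of
length $2\pi$ in $\mathbb{R}^d$ with curvature $\kappa$, the lowest
eigenvalue of $-d^2/ds^2+\kappa^2$ is at least $1$. We find all extremal
curves and, for convex curves, a correction term. As applications we
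solve a problem of Exner, Harrell and Loss and obtain a sharp two-state
Lieb--Thirring inequality on the circle with arbitrary magnetic flux.}
\end{quote}

\section{Introduction}\label{sec1}

The Wirtinger inequality
\begin{equation}\label{Wirt}
\int_0^{2\pi}|X(s)|^2ds\le\int_0^{2\pi}|X'(s)|^2ds
\end{equation}
holds for $2\pi$-periodic vector functions with zero mean. The ovals
problem asks whether it remains true when the zero mean condition is
imposed on the direction $t=X/|X|$ instead of on $X$.

In that case $t$ is the unit tangent of a closed curve $\gamma$ of
length $2\pi$ with curvature $\kappa=|t'|$. For $u=|X|$ we have
$|X'|^2=u'^2+\kappa^2u^2$, and \eqref{Wirt} becomes
\begin{equation}\label{ovals}
\|u\|^2\le\|u'\|^2+\|\kappa u\|^2,\qquad u\in H^1(\Sone).
\end{equation}
Throughout the paper $\Sone=\mathbb{R}/2\pi\mathbb{Z}$ and $\|\cdot\|$
is the norm in $L_2(\Sone)$. Thus the question is whether the lowest
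eigenvalue $\lambda(\gamma)$ of the periodic Schr\"odinger operator
$-d^2/ds^2+\kappa^2$ satisfies $\lambda(\gamma)\ge1$.

This was conjectured for plane ovals by Benguria and Loss~\cite{BL}, who
showed that it implies the Lieb--Thirring conjecture for the sum of two
eigenvalues on the line. The problem for space curves, in the
form~\eqref{Wirt}, was studied by Burchard and Thomas~\cite{BT}. One of
its difficulties is that $\lambda(\gamma)=1$ for the whole family of
curves with tangent
\begin{equation}\label{family}
t(s)=\frac{(a\cos s,\ b\sin s)}{\sqrt{a^2\cos^2s+b^2\sin^2s}}\,,
\qquad a,b>0,
\end{equation}
which joins the circle to a segment traversed twice.

The bound $\lambda(\gamma)\ge1/2$ of~\cite{BL} was raised by Linde to
$0.6$ and then to $0.81$ \cite{Linde1}, \cite{Linde2}. The best bound
known to us, still smaller than $1$, is due to Suragan~\cite{Sur}. The
curves~\eqref{family} are local minimizers~\cite{BT}.
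Denzler~\cite{Den} proved that global minimizers exist and are plane
convex curves, and Bernstein and Mettler~\cite{BM} studied the
projective symmetry of the problem. The Lieb--Thirring conjecture on the
line has recently been proved by Read and Schulz~\cite{RS} for the sum
of eigenvalues, and in~\cite{OAI} for the remaining exponents. These
results do not contain~\eqref{ovals}: a pair of functions on the line
corresponds to a function $u$ that vanishes at a point, whereas the
ground state on $\gamma$ is positive.

We prove~\eqref{ovals} for all closed curves in $\mathbb{R}^d$, $d\ge2$,
and show that \eqref{family} are the only extremal curves
(Theorem~\ref{T:main}).

Our first lemma resembles an estimate of Ilyin, Laptev, Loss and
Zelik~\cite{ILLZ}. They derive sharp interpolation inequalities with
correction terms from the bound
\begin{equation}\label{ILLZ}
|u(0)|^2\le\biggl(\frac1{2\pi}\sum_{k\ne0}\frac1{k^2+\mu}\biggr)
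\bigl(\|u'\|^2+\mu\|u\|^2\bigr),\qquad\mu>-1,
\end{equation}
for $u$ with zero mean. This is a weighted Cauchy--Schwarz inequality
for Fourier coefficients. The constant is the Green's function on the
diagonal, and the free parameter $\mu$ is chosen at the end. In
\S\,\ref{sec2} we use a similar argument at the end point $\mu=-1$ and
keep the zero mode, which reverses the inequality. The delta function is
replaced by a function $f$, and this function is now the free parameter.

The main step is the choice of $f$, made in \S\,\ref{sec3}. For a convex
curve with tangent $e^{i\theta(s)}$ we build it from the analytic
function
$$
F(w)=\exp\biggl(-2\sum_{k=1}^\infty\frac{m_k}k\,w^k\biggr),\qquad
m_k=\frac1{2\pi}\int_0^{2\pi}e^{ik\theta(s)}ds.
$$
The curve is closed exactly when $m_1=0$, that is, when $F$ has no
linear term. Writing $F(w)=1+\sum_{n\ge1}c_nw^{n+1}$ we obtain
\eqref{ovals} with a correction term:
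\begin{equation}\label{corr-intro}
\biggl(1+\sum_{n=2}^\infty\Bigl(n-\frac1n\Bigr)|c_n|^2\biggr)
\bigl(\|u\|^2-\|u'\|^2\bigr)\le\|\kappa u\|^2.
\end{equation}

In \S\,\ref{sec4} we show that the curvature of any closed curve
dominates pointwise the curvature of a closed plane convex curve of the
same length. This completes the proof of~\eqref{ovals}. The extremal
curves are then found from the correction term.

In \S\,\ref{sec5} we consider the operator $-d^2/ds^2+g\kappa^2$. Exner,
Harrell and Loss~\cite{EHL} proved that among plane curves the circle
minimizes its lowest eigenvalue $\lambda_g(\gamma)$ for $0<g\le1/4$ and
does not do so for $g>1$. They left the range in between open. We show
that
$$
\inf_\gamma\lambda_g(\gamma)=\min(g,1),\qquad g>0,
$$
and that the circle is the only minimizer for $0<g<1$. We also prove
that \eqref{Wirt} holds for every loop whose geometric median is at the
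origin.

Finally, in \S\,\ref{sec6} we prove that two orthonormal functions on
the circle satisfy the sharp inequality
\begin{equation}\label{LT2}
\int_0^{2\pi}\bigl(|\phi_1|^2+|\phi_2|^2\bigr)^3dx\le
\frac4{\pi^2}\sum_{j=1}^2\int_0^{2\pi}|i\phi_j'-A(x)\phi_j|^2dx
\end{equation}
for every magnetic potential $A$. The corresponding inequality
in~\cite{ILLZ} covers any number of functions, but its constant is at
least $1$ and tends to infinity as the flux approaches an integer.

\section{Reverse Green's function inequality}\label{sec2}

We write Fourier series as $f(s)=\sum_{k\in\mathbb{Z}}f_ke^{iks}$. The
kernel of $d^2/ds^2+1$ on $\Sone$ is spanned by $e^{\pm is}$. For a real
$f\in L_2(\Sone)$ with $f_{\pm1}=0$, the quadratic form of the Green's
function of this operator is
$$
G(f):=2\pi\sum_{k\ne\pm1}\frac{|f_k|^2}{1-k^2}\,.
$$

\begin{lemma}\label{L:reverse}
Let $f\in L_2(\Sone)$ be real, with $f_{\pm1}=0$ and $G(f)>0$. Then for
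all $u\in H^1(\Sone)$
\begin{equation}\label{reverse}
G(f)\bigl(\|u\|^2-\|u'\|^2\bigr)\le
\biggl|\int_0^{2\pi}fu\,ds\biggr|^2.
\end{equation}
\end{lemma}

\begin{proof}
Define $P,Q\ge0$ by
$$
P^2=\sum_{|k|\ge2}\frac{|f_k|^2}{k^2-1}\,,\qquad
Q^2=\sum_{|k|\ge2}(k^2-1)|u_k|^2.
$$
Then
$$
G(f)=2\pi\bigl(|f_0|^2-P^2\bigr),\qquad
\|u\|^2-\|u'\|^2=2\pi\bigl(|u_0|^2-Q^2\bigr).
$$
Hence $|f_0|>P$. We may assume that $|u_0|>Q$, since otherwise
\eqref{reverse} is trivial. The Cauchy--Schwarz inequality with weights
$k^2-1$ gives
$$
\frac1{2\pi}\biggl|\int_0^{2\pi}fu\,ds\biggr|\ge
|f_0||u_0|-\sum_{|k|\ge2}|f_k||u_k|\ge|f_0||u_0|-PQ>0.
$$
It remains to use the identity
$$
\bigl(|f_0||u_0|-PQ\bigr)^2=
\bigl(|f_0|^2-P^2\bigr)\bigl(|u_0|^2-Q^2\bigr)
+\bigl(|f_0|Q-|u_0|P\bigr)^2.\qedhere
$$
\end{proof}

The next lemma expresses $G(f)$ in a form that is invariant under
changes of variable.

\begin{lemma}\label{L:area}
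Let $Z\colon\Sone\to\mathbb{C}$ be smooth and let $Z'(s)=f(s)e^{is}$
with $f$ real. Then $f_{\pm1}=0$ and
\begin{equation}\label{area}
G(f)=\Im\int_0^{2\pi}\overline{Z}\,Z'\,ds.
\end{equation}
\end{lemma}

\begin{proof}
We have $ikZ_k=f_{k-1}$. Taking $k=0$ gives $f_{-1}=0$, and then
$f_1=\overline{f_{-1}}=0$. By Parseval's identity
$$
\Im\int_0^{2\pi}\overline{Z}\,Z'\,ds=2\pi\sum_kk|Z_k|^2=
2\pi\sum_{j\ne\pm1}\frac{|f_j|^2}{1+j}\,.
$$
Since $|f_j|=|f_{-j}|$, we can replace $\frac1{1+j}$ by
$\frac12\bigl(\frac1{1+j}+\frac1{1-j}\bigr)=\frac1{1-j^2}$.
\end{proof}

\begin{remark}
For $f>0$ both lemmas have a classical meaning. The curve $Z$ is convex
with radius of curvature $f$, the number $G(f)$ is twice the area it
encloses, and \eqref{reverse} is Minkowski's inequality for mixed areas.
The use of Fourier series in this context goes back to Hurwitz,
see~\cite{Groemer}.
\end{remark}

\section{Convex curves and correction term}\label{sec3}

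Let $\Theta$ be the set of non-decreasing functions
$\theta\in H^1_{\mathrm{loc}}(\mathbb{R})$ such that
$$
\theta(s+2\pi)=\theta(s)+2\pi,\qquad
\int_0^{2\pi}e^{i\theta(s)}ds=0.
$$
These are the tangent angles of closed plane convex curves of length
$2\pi$ with curvature $\theta'\in L_2(\Sone)$. For $\theta\in\Theta$ we
set
$$
m_k=\frac1{2\pi}\int_0^{2\pi}e^{ik\theta(s)}ds,\qquad k\in\mathbb{Z}.
$$
Since $|m_k|\le1$ and $m_1=0$, we can define the numbers $c_n$ by
\begin{equation}\label{F}
F(w):=\exp\biggl(-2\sum_{k=2}^\infty\frac{m_k}k\,w^k\biggr)
=1+\sum_{n=1}^\infty c_nw^{n+1},\qquad|w|<1.
\end{equation}
Each $c_n$ is a polynomial in $m_2,\dots,m_{n+1}$. Let
$$
D(\theta):=\sum_{n=2}^\infty\Bigl(n-\frac1n\Bigr)|c_n|^2.
$$

\begin{theorem}\label{T:convex}
Let $\theta\in\Theta$. Then $0\le D(\theta)\le1$, and for all
$u\in H^1(\Sone)$
\begin{equation}\label{corr}
\bigl(1+D(\theta)\bigr)\bigl(\|u\|^2-\|u'\|^2\bigr)\le\|\theta'u\|^2.
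\end{equation}
\end{theorem}

\begin{proof}
In proving \eqref{corr} we may assume that $\|u\|>\|u'\|$.

\smallskip
\emph{Smooth strictly convex curves.}
Suppose first that $\theta\in C^\infty$ and $\theta'>0$, and let
$s=\sigma(\varphi)$ be the inverse of $\varphi=\theta(s)$. The function
$\sigma'$ is smooth and periodic, and
$m_k=\frac1{2\pi}\int_0^{2\pi}e^{ik\varphi}\sigma'(\varphi)d\varphi$.
Therefore the $m_k$ decay faster than any power of $k$, the function $F$
is smooth in the closed unit disc, and
$$
\sigma'(\varphi)=1+2\Re\sum_{k=2}^\infty m_ke^{-ik\varphi}.
$$
We have $F(e^{-i\varphi})=e^{h(\varphi)}$, where
$$
h(\varphi)=-2\sum_{k=2}^\infty\frac{m_k}k\,e^{-ik\varphi},\qquad
h'(\varphi)=2i\sum_{k=2}^\infty m_ke^{-ik\varphi}.
$$
Thus $\Im h'=\sigma'-1$, so that
$\sigma(\varphi)=s_0+\varphi+\Im h(\varphi)$ with a real constant $s_0$.
Set $\nu=e^{\Re h}>0$. The function
$\Phi(\varphi):=e^{is_0}e^{i\varphi}F(e^{-i\varphi})$ then has the two
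representations
\begin{equation}\label{Phi}
\Phi(\varphi)=\nu(\varphi)e^{i\sigma(\varphi)}
=e^{is_0}\biggl(e^{i\varphi}+\sum_{n=1}^\infty c_ne^{-in\varphi}\biggr).
\end{equation}
The series has no constant term; this is where we use that the curve is
closed. Hence $\Phi$ has the periodic primitive
$$
W(\varphi)=-ie^{is_0}\biggl(e^{i\varphi}
-\sum_{n=1}^\infty\frac{c_n}n\,e^{-in\varphi}\biggr).
$$

We now choose
$$
v(s):=\nu(\theta(s)),\qquad f(s):=\theta'(s)v(s),\qquad
Z(s):=W(\theta(s)).
$$
The first representation in~\eqref{Phi} gives $Z'(s)=f(s)e^{is}$. By
Lemma~\ref{L:area} we have $f_{\pm1}=0$, and the substitution
$\varphi=\theta(s)$ in~\eqref{area} gives
\begin{equation}\label{S1}
G(f)=\Im\int_0^{2\pi}\overline{W}\,W'\,d\varphi=
2\pi\biggl(1-\sum_{n=1}^\infty\frac{|c_n|^2}n\biggr).
\end{equation}
On the other hand, $\Im(\overline\Phi\,\Phi')=\nu^2\sigma'$, and
therefore
\begin{equation}\label{S2}
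\|v\|^2=\int_0^{2\pi}\nu^2\sigma'\,d\varphi=
\Im\int_0^{2\pi}\overline\Phi\,\Phi'\,d\varphi=
2\pi\biggl(1-\sum_{n=1}^\infty n|c_n|^2\biggr).
\end{equation}
Since $\|v\|>0$, it follows from~\eqref{S2} that $D(\theta)<1$. It also
follows that $\|v\|^2\le2\pi$. Subtracting \eqref{S2} from \eqref{S1} we
obtain
$$
G(f)=\|v\|^2+2\pi D(\theta)\ge\bigl(1+D(\theta)\bigr)\|v\|^2>0.
$$
Lemma~\ref{L:reverse} and the Cauchy--Schwarz inequality now give
$$
\bigl(1+D(\theta)\bigr)\|v\|^2\bigl(\|u\|^2-\|u'\|^2\bigr)\le
\biggl|\int_0^{2\pi}v\,\theta'u\,ds\biggr|^2\le\|v\|^2\|\theta'u\|^2,
$$
which is~\eqref{corr}.

\smallskip
\emph{General convex curves.}
Let $\theta\in\Theta$. With non-negative mollifiers $\eta_j$ we set
$$
\vartheta_j(s)=(1-1/j)(\theta*\eta_j)(s)+s/j.
$$
These functions are smooth, $\vartheta_j'>0$ and
$\vartheta_j(s+2\pi)=\vartheta_j(s)+2\pi$. They converge to $\theta$ in
$H^1(0,2\pi)$ and hence uniformly. To restore the condition $m_1=0$ we
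consider the $C^1$ map
$$
\Psi(\beta,\vartheta)=\int_0^{2\pi}
\exp\bigl(i(\vartheta-\beta_1\sin\vartheta+\beta_2\cos\vartheta)\bigr)ds
$$
from $\mathbb{R}^2\times C([0,2\pi];\mathbb{R})$ to
$\mathbb{C}=\mathbb{R}^2$. We have $\Psi(0,\theta)=0$ and
$$
\partial_\beta\Psi(0,\theta)=\int_0^{2\pi}N(s)N(s)^Tds,\qquad
N=(-\sin\theta,\cos\theta)^T.
$$
This matrix is positive definite, because $N$ is continuous and takes
every value on the unit circle. By the implicit function theorem there
are $\beta^j\to0$ with $\Psi(\beta^j,\vartheta_j)=0$ for large $j$. The
smooth functions
$$
\theta_j=\vartheta_j-\beta^j_1\sin\vartheta_j+\beta^j_2\cos\vartheta_j
$$
have positive derivative once $|\beta^j|<1$. They belong to $\Theta$ and
converge to $\theta$ in $H^1(0,2\pi)$.

Since $u$ is bounded, $\|\theta_j'u\|\to\|\theta'u\|$. Each $m_k$, and
hence each $c_n$, converges as well. By Fatou's lemma
$D(\theta)\le\liminf_jD(\theta_j)\le1$, and \eqref{corr} passes to the
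limit.
\end{proof}

\begin{remark}
The function $F$ comes from conformal mapping. Namely, $F(1/z)$ is the
derivative of the Schwarz--Christoffel map of $\{|z|>1\}$ onto the
exterior of a convex set whose tangent turns by the angle $ds$ at the
image of $e^{i\theta(s)}$. The equality $m_1=0$ is the usual condition
for this map to be single-valued, see~\cite{DT}, and \eqref{S1} is
Gronwall's area formula. Thus the arc length of $\gamma$ becomes the
tangent angle of an auxiliary convex curve, and the tangent angle of
$\gamma$ becomes its conformal parameter.
\end{remark}

\begin{remark}
From~\eqref{F} we find $c_1=-m_2$, $c_2=-\frac23m_3$ and
$c_3=\frac12(m_2^2-m_4)$. Hence \eqref{corr} also holds with $D(\theta)$
replaced by
$$
\tfrac23\bigl(|m_3|^2+|m_4-m_2^2|^2\bigr).
$$
\end{remark}

\section{Proof of the ovals inequality}\label{sec4}

By a closed curve we mean a map $\gamma\in H^2(\Sone;\mathbb{R}^d)$,
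$d\ge2$, with $|\gamma'|=1$. Self-intersections are allowed.
Equivalently, we are given $t=\gamma'\in H^1(\Sone;\mathbb{R}^d)$ with
$|t|=1$ and $\int_0^{2\pi}t\,ds=0$. The curvature $\kappa=|t'|$ is the
speed of $t$ on the unit sphere, so the angle between two tangents
satisfies
\begin{equation}\label{angle}
\angle\bigl(t(s),t(r)\bigr)\le\biggl|\int_r^s\kappa(\xi)\,d\xi\biggr|.
\end{equation}

\subsection*{Reduction to convex curves}
Denzler~\cite{Den} proved planarity and convexity for the minimizers of
$\lambda(\gamma)$. We use instead a comparison that is valid for every
curve. The last step of its proof is the standard argument for Schur's
comparison theorem, see~\cite{Chern}.

\begin{lemma}\label{L:reduction}
For every closed curve there is a $\theta\in\Theta$ with
$\theta'\le\kappa$ almost everywhere. If $\theta'=\kappa$ almost
everywhere, then $t=O(\cos\theta,\sin\theta)$ for some linear isometry
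$O\colon\mathbb{R}^2\to\mathbb{R}^d$.
\end{lemma}

\begin{proof}
We first recall why $\int_0^{2\pi}\kappa\,ds\ge2\pi$ (Fenchel's
theorem). Suppose not, and let $r_1,r_2$ divide $\Sone$ into two arcs of
equal total curvature. By~\eqref{angle},
$\angle(t(s),t(r_1))+\angle(t(s),t(r_2))<\pi$ for all $s$. Hence
$t(s)\cdot(t(r_1)+t(r_2))>0$ for all $s$, which is impossible since $t$
has zero mean.

It follows that the convex and weakly compact set
$$
\mathcal K=\Bigl\{p\in L_2(\Sone)\colon\ 0\le p\le\kappa,\
\int_0^{2\pi}p\,ds=2\pi\Bigr\}
$$
is not empty. For $p\in\mathcal K$ let $\theta$ be a primitive of $p$.
The functional $p\mapsto\bigl|\int_0^{2\pi}e^{i\theta}ds\bigr|$ is
weakly continuous on $\mathcal K$, so it attains its minimum $\ell$ at
some $p$. We have to show that $\ell=0$.

Suppose that $\ell>0$. Adding a constant to $\theta$, we may assume that
$$
\int_0^{2\pi}\cos\theta\,ds=\ell,\qquad\int_0^{2\pi}\sin\theta\,ds=0.
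$$
Then $y(s)=\int_0^s\sin\theta(\xi)\,d\xi$ is periodic. For
$\tilde p\in\mathcal K$ the function
$\eta(s)=\int_0^s(\tilde p-p)\,d\xi$ is also periodic, and minimality
gives
\begin{equation}\label{first}
0\le\frac d{d\varepsilon}\bigg|_{\varepsilon=0}
\biggl|\int_0^{2\pi}e^{i(\theta+\varepsilon\eta)}ds\biggr|
=-\int_0^{2\pi}\eta\sin\theta\,ds=\int_0^{2\pi}y\,(\tilde p-p)\,ds.
\end{equation}

Choose $s_*$ with $\theta(s_*)=0$ and let
$$
s_-=\max\{s\colon\theta(s)=-\pi\},\qquad
s_+=\min\{s\colon\theta(s)=\pi\}.
$$
Then $|\theta|<\pi$ on $(s_-,s_+)$, and $\theta=\pi$ on the interval
$[s_+,s_-+2\pi]$, which may be a single point. On this interval $y$ is
constant, so $y(s_-)=y(s_+)=:M$. The function $y$ is non-increasing on
$[s_-,s_*]$ and non-decreasing on $[s_*,s_+]$, and it is strictly
monotone near the ends $s_\pm$. Hence $y<M$ on $(s_-,s_+)$.

We claim that $p=\kappa$ almost everywhere on $(s_-,s_+)$. Otherwise
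there are $\delta>0$ and a set $E\subset(s_-,s_+)$ of positive measure
on which $p<\kappa$ and $y\le M-2\delta$. Take an interval
$I=(r,s_+)\subset(s_-,s_+)$ on which $y\ge M-\delta$. By the definition
of $s_+$ we have $\int_Ip\,ds>0$. We can therefore choose
$\varepsilon_1,\varepsilon_2\in(0,1]$ so that
$$
\tilde p=p+\varepsilon_1(\kappa-p)\mathbf 1_E
-\varepsilon_2\,p\,\mathbf 1_I
$$
has integral $2\pi$. Then $\tilde p\in\mathcal K$ and
$\int_0^{2\pi}y(\tilde p-p)\,ds<0$, contrary to~\eqref{first}. This
proves the claim.

By the claim and~\eqref{angle},
$\angle(t(s),t(s_*))\le|\theta(s)|\le\pi$ for $s\in[s_-,s_+]$, and so
$$
t(s)\cdot t(s_*)\ge\cos\theta(s).
$$
This also holds on $[s_+,s_-+2\pi]$, where $\cos\theta=-1$. Integration
over the period gives $0\ge\ell$, a contradiction. Thus $\ell=0$ and
$\theta\in\Theta$.

Finally, let $\theta'=\kappa$. Applying~\eqref{angle} to both arcs of
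$\Sone$ between $r$ and $s$, we obtain
$$
t(s)\cdot t(r)\ge\cos\bigl(\theta(s)-\theta(r)\bigr).
$$
Both sides are continuous and have zero mean in $s$, so they are equal.
The families $\{t(s)\}$ and $\{(\cos\theta(s),\sin\theta(s))\}$
therefore have the same scalar products, and hence differ by a linear
isometry.
\end{proof}

\subsection*{The inequality and its extremals}

\begin{theorem}\label{T:main}
For every closed curve $\gamma$ of length $2\pi$ in $\mathbb{R}^d$
inequality~\eqref{ovals} holds, that is,
$$
\lambda(\gamma)\ge1.
$$
Equality holds if and only if $\gamma$ lies in a plane and its tangent
is given by~\eqref{family}, in suitable orthonormal coordinates and
after a shift of $s$. The ground state is then
$u(s)=(a^2\cos^2s+b^2\sin^2s)^{1/2}$.
\end{theorem}

\begin{proof}
Take $\theta$ from Lemma~\ref{L:reduction}. By Theorem~\ref{T:convex},
\begin{equation}\label{chain}
\|u\|^2-\|u'\|^2\le\|\theta'u\|^2\le\|\kappa u\|^2,
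\end{equation}
which is~\eqref{ovals}.

Suppose that $\lambda(\gamma)=1$. Since $\kappa^2\in L_1(\Sone)$, the
ground state $u$ is unique up to a factor and can be taken strictly
positive. For this $u$ both inequalities in~\eqref{chain} are
equalities. The second gives $\theta'=\kappa$, so $\gamma$ is a plane
curve with tangent angle $\theta$. The first gives
$\|u\|^2-\|u'\|^2=\|\theta'u\|^2>0$, and then \eqref{corr} forces
$D(\theta)=0$.

Thus $F(w)=1-qw^2$ with $q=m_2$. We have $|q|<1$, because $e^{2i\theta}$
is not constant, and after a rotation of the plane $0\le q<1$. Taking
logarithms in~\eqref{F}, we find $m_{2j}=q^j$ and $m_{2j+1}=0$ for
$j\ge0$. The image of the measure $ds$ under $\theta$ therefore has the
density
$$
\sum_{j\in\mathbb{Z}}q^{|j|}e^{-2ij\varphi}
=\frac{ab}{b^2\cos^2\varphi+a^2\sin^2\varphi}\,,\qquad
a=1+q,\quad b=1-q.
$$
So $\theta$ is strictly increasing, and this density is the derivative
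of its inverse $\sigma$. We shift $s$ so that $\theta(0)=0$. Integration
gives $\sigma(\varphi)=\arg(b\cos\varphi+ia\sin\varphi)$, and hence
$\theta(s)=\arg(a\cos s+ib\sin s)$. This is~\eqref{family}.

Conversely, the field~\eqref{family} satisfies $t(s+\pi)=-t(s)$ and so
defines a closed curve. For $X=(a\cos s,b\sin s)$ and $u=|X|$ we have
$$
\|u'\|^2+\|\kappa u\|^2=\|X'\|^2=\|X\|^2=\|u\|^2.\qedhere
$$
\end{proof}

Applying the theorem to $t=X/|X|$ and $u=|X|$, we answer the question
posed at the beginning of \S\,\ref{sec1}.

\begin{corollary}\label{C:X}
If $X\in H^1(\Sone;\mathbb{R}^d)$ vanishes nowhere and $X/|X|$ has zero
mean, then $\|X\|\le\|X'\|$.
\end{corollary}

\section{Coupling constant and Wirtinger-type inequality}\label{sec5}

\subsection*{The problem of Exner, Harrell and Loss}
Recall that $\lambda_g(\gamma)$ denotes the lowest eigenvalue of
$-d^2/ds^2+g\kappa^2$ on $\Sone$.

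\begin{theorem}\label{T:g}
Let $\gamma$ be a closed curve of length $2\pi$ in $\mathbb{R}^d$. If
$0<g<1$, then $\lambda_g(\gamma)\ge g$, with equality if and only if
$\gamma$ is a unit circle. If $g>1$, then $\lambda_g(\gamma)>1$ and
$\inf_\gamma\lambda_g(\gamma)=1$.
\end{theorem}

\begin{proof}
Let $u>0$ be the ground state with $\|u\|=1$. For $0<g<1$ inequality
\eqref{ovals} gives
$$
\lambda_g(\gamma)=g\bigl(\|u'\|^2+\|\kappa u\|^2\bigr)+(1-g)\|u'\|^2
\ge g.
$$
In the case of equality $u$ is constant and is extremal
in~\eqref{ovals}. By Theorem~\ref{T:main} the curve is then
\eqref{family} with $a=b$, which is the unit circle. For the unit circle
clearly $\lambda_g=g$.

For $g>1$ we have $\lambda_g(\gamma)\ge1+(g-1)\|\kappa u\|^2>1$. Let
$\gamma$ consist of two parallel segments of length $\pi(1-\varepsilon)$
joined by semicircles of radius $\varepsilon$. Testing with the first
Dirichlet eigenfunction of one segment gives
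$\lambda_g(\gamma)\le(1-\varepsilon)^{-2}$.
\end{proof}

\subsection*{Wirtinger inequality at the median}
The geometric median of a continuous loop $X$ is the point $z$ that
minimizes $\int_0^{2\pi}|X(s)-z|\,ds$. It is unique. Indeed, if
$z\ne z'$ were two minimizers, then by convexity
$|2X-z-z'|=|X-z|+|X-z'|$ everywhere. The loop would then lie on the line
through $z$ and $z'$, outside the open segment between them. Being
connected, it would be everywhere closer to one of these points than to
the other, which is impossible.

\begin{theorem}\label{T:median}
Let $X\in H^1(\Sone;\mathbb{R}^d)$, $d\ge1$, have geometric median $z$
and mean $X_0$. Then $\|X-z\|\le\|X'\|$ or, equivalently,
$$
\|X-X_0\|^2\le\|X'\|^2-2\pi|X_0-z|^2.
$$
\end{theorem}

\begin{proof}
The loop may pass through $z$, so we regularize. For $0<\varepsilon<1$
let $z_\varepsilon$ minimize
$\int_0^{2\pi}(|X-\zeta|^2+\varepsilon^2)^{1/2}ds$ over
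$\zeta\in\mathbb{R}^d$, and set
$w=(|X-z_\varepsilon|^2+\varepsilon^2)^{-1/2}$. Then
$\int_0^{2\pi}(X-z_\varepsilon)w\,ds=0$. In particular $z_\varepsilon$
lies in the convex hull of the loop, and $J:=\int_0^{2\pi}w\,ds$ is
bounded below by a positive constant independent of $\varepsilon$. Every
limit point of $z_\varepsilon$ as $\varepsilon\to0$ is a median, so
$z_\varepsilon\to z$. Let
$$
\omega(s)=\frac{2\pi}J\int_0^sw(\xi)\,d\xi,\qquad
Y=\bigl(X-z_\varepsilon,\ \varepsilon\cos\omega,\
\varepsilon\sin\omega\bigr).
$$
Then $Y\in H^1(\Sone;\mathbb{R}^{d+2})$, $|Y|=1/w>0$, and $Y/|Y|=wY$ has
zero mean. By Corollary~\ref{C:X} and the bound $w\le1/\varepsilon$,
$$
\|X-z_\varepsilon\|^2\le\|Y\|^2\le\|Y'\|^2
=\|X'\|^2+\frac{4\pi^2\varepsilon^2}{J^2}\|w\|^2
\le\|X'\|^2+\frac{4\pi^2\varepsilon}J\,.
$$
It remains to let $\varepsilon\to0$.
\end{proof}

\section{Two-state Lieb--Thirring estimates on the circle}\label{sec6}

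Let $A\in L_1(\Sone)$ be real, with flux
$\alpha=\frac1{2\pi}\int_0^{2\pi}A\,dx$. Integer flux is allowed. The
form domain of $(i\,d/dx-A)^2$ consists of the absolutely continuous
periodic functions $\phi$ with $i\phi'-A\phi\in L_2(\Sone)$. The proof
below uses the change of variables of~\cite{BL}, which for complex
functions leads to curves in $\mathbb{R}^3$.

\begin{theorem}\label{T:LT}
Inequality~\eqref{LT2} holds for any two functions $\phi_1,\phi_2$ in
the form domain that are orthonormal in $L_2(\Sone)$. The constant
$4/\pi^2$ is sharp for every $A$, and it is attained if
$\alpha\in\frac12+\mathbb{Z}$.
\end{theorem}

\begin{proof}
Set $\psi_j(x)=\exp\bigl(i\int_0^xA\,d\xi\bigr)\phi_j(x)$ and
$\psi=(\psi_1,\psi_2)$. Then $|\psi_j'|=|i\phi_j'-A\phi_j|$, and
$e^{-i\alpha x}\psi\in H^1(\Sone;\mathbb{C}^2)$.

We may assume that $\psi$ is smooth and vanishes nowhere. To see this,
approximate $e^{-i\alpha x}\psi$ in $H^1$ by a smooth loop in
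$\mathbb{C}^2$, subtract a small constant vector that does not lie on
this loop, and restore orthonormality by an invertible constant matrix
close to the identity.

Let $\rho=|\psi_1|^2+|\psi_2|^2$ and
$$
X=\bigl(|\psi_1|^2-|\psi_2|^2,\ 2\psi_1\overline{\psi_2}\,\bigr)
\in\mathbb{R}\times\mathbb{C}=\mathbb{R}^3.
$$
Then $X$ is periodic, $|X|=\rho>0$, and $\int_0^{2\pi}X\,dx=0$ by
orthonormality. A direct calculation gives
$$
\Bigl|\frac{dX}{dx}\Bigr|^2=4\rho|\psi'|^2
-4\bigl(\Im(\overline{\psi_1}\psi_1'+\overline{\psi_2}\psi_2')\bigr)^2
\le4\rho|\psi'|^2.
$$
Since $\int_0^{2\pi}\rho\,dx=2$, the map
$x\mapsto s=\pi\int_0^x\rho\,d\xi$ is a diffeomorphism of $\Sone$, and
$$
\int_0^{2\pi}\frac X{|X|}\,ds=\pi\int_0^{2\pi}X\,dx=0.
$$
Corollary~\ref{C:X} in the variable $s$ now gives
$$
\pi\int_0^{2\pi}\rho^3dx=\int_0^{2\pi}|X|^2ds\le
\int_0^{2\pi}\Bigl|\frac{dX}{ds}\Bigr|^2ds
\le\frac4\pi\int_0^{2\pi}|\psi'|^2dx,
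$$
which is~\eqref{LT2}.

For half-integer $\alpha$ the functions
$\psi_{1,2}=(2\pi)^{-1/2}e^{\pm ix/2}$ give equality. For arbitrary
$\alpha$ we use that $4/\pi^2$ is the sharp constant in the inequality
$\int_{\mathbb{R}}|\chi|^6dx\le\frac4{\pi^2}\int_{\mathbb{R}}|\chi'|^2dx$
for $\chi$ normalized in $L_2(\mathbb{R})$, see~\cite{Nagy}. This
inequality is invariant under translations and normalized dilations.
Sharpness follows by taking for $\psi_1,\psi_2$ two compactly supported
almost extremal functions with disjoint supports in $(0,2\pi)$.
\end{proof}

\begin{corollary}\label{C:LT}
Let $0\le V\in L_{3/2}(\Sone)$ and let $E_1\le E_2$ be the two lowest
eigenvalues of $(i\,d/dx-A)^2-V$. Then
$$
-(E_1+E_2)\le\frac4{3\sqrt3\,\pi}\int_0^{2\pi}V^{3/2}dx.
$$
Equality holds for $\alpha=1/2$ and $V\equiv3/4$.
\end{corollary}

\begin{proof}
We apply~\eqref{LT2} to the first two eigenfunctions and obtain
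$$
-(E_1+E_2)\le\int_0^{2\pi}\Bigl(V\rho-\frac{\pi^2}4\rho^3\Bigr)dx.
$$
The maximum of the integrand over $\rho\ge0$ is
$\frac4{3\sqrt3\,\pi}V^{3/2}$. For $\alpha=1/2$ and $V\equiv3/4$ we have
$E_1=E_2=-1/2$, and both sides of the inequality equal $1$.
\end{proof}

\end{document}
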